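\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}

\title{Asymptotic equivalence of time series regression\\ and Gaussian white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonparametric regression and volatility models whose regressors may be lagged responses or long-range dependent. Let the unknown function have $d$ variables and H\"older smoothness $s$, and let the regressors have memory index $H$. We prove that the experiment is asymptotically equivalent, in Le Cam's sense, to a Gaussian white noise experiment if $s>d/2$ and $H<1/2+s/(2s+d)$. The errors need not be Gaussian. The first condition is necessary for every design, and the second is necessary for long-memory linear processes. For nonlinear autoregression, this lowers the known smoothness requirement from $5/2$ to the optimal $1/2$ and extends the theory to every order and to unknown volatility. As an application, we obtain simultaneous confidence bands whose coverage error decays polynomially and whose width is governed by the Fisher information.
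\end{abstract}

\section{Introduction}

Let $(X_i,Y_i)$, $1\le i\le n$, be observations from the model
\begin{equation}\label{eq:model}
Y_i=\mu(X_i)+\sigma(X_i)\eta_i,
\end{equation}
in which $X_i\in\R^d$ and the functions $\mu$ and $\sigma$ are unknown. The errors $\eta_i$ are i.i.d., and each is independent of $X_i$ and of all earlier observations. The regressor can be an external time series, possibly with long memory. It can also consist of past responses,
\begin{equation}\label{eq:ar}
X_i=(Y_{i-1},\ldots,Y_{i-d}),
\end{equation}
and then (\ref{eq:model}) is the nonlinear autoregression of order $d$.

A recurring finding is that smoothing hides the dependence. Robinson (1983) showed that kernel estimates have the same pointwise limits as for independent data. For maximum deviations, see Neumann and Kreiss (1998), Zhao and Wu (2008) and Liu and Wu (2010). The last paper extends the Gumbel limit of Bickel and Rosenblatt (1973) to a wide class of causal processes. It calibrates simultaneous confidence bands by simulating independent data, and it finds a dichotomy under long-range dependence. Later work treats integrated regressors [Li et al.\ (2017)] and sieve M-estimates [Luo and Zhou (2026)]. Each of these results concerns a particular statistic. Behind them lies a more basic question. Does the time series carry the same information as an independent sample, so that \emph{every} procedure and every lower bound can be moved from one to the other?

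Le Cam (1986) provides the language for this question. For experiments $\cE=(P_\theta)$ and $\cG=(Q_\theta)$ with a common parameter set $\Theta$, put
\[
\delta(\cE,\cG;\Theta)=\inf_{\mathsf K}\sup_{\theta\in\Theta}\|\mathsf KP_\theta-Q_\theta\|_{\rm TV},\qquad
\Delta(\cE,\cG;\Theta)=\max\{\delta(\cE,\cG;\Theta),\delta(\cG,\cE;\Theta)\}.
\]
The infimum is over Markov kernels, and $\|\cdot\|_{\rm TV}$ is the largest difference between the probabilities of an event. For losses with values in $[0,1]$, any risk function attainable in one experiment is attainable in the other to within $\Delta$. Two sequences of experiments are \emph{asymptotically equivalent} if $\Delta\to0$.

For independent data, equivalence with Gaussian white noise goes back to Brown and Low (1996) and Nussbaum (1996). In dimension one it holds for H\"older smoothness $s>1/2$, also with random design [Brown et al.\ (2002)] or with non-Gaussian errors [Grama and Nussbaum (2002)]. It fails at $s=1/2$ [Brown and Zhang (1998)]. Rei\ss\ (2008) reached $s>d/2$ in dimension $d$ for Gaussian errors. For dependent data, Dalalyan and Rei\ss\ (2006, 2007) treated continuously observed ergodic diffusions, and Schmidt-Hieber (2014) treated fractional noise on a fixed design. The work closest to ours is Grama and Neumann (2006). They proved local equivalence for first-order autoregression with known constant volatility, under the condition $s>5/2$. There are two obstacles to going further. The next regressor depends on the present error, so one cannot condition on the design. Also, the Hungarian construction, which is the usual tool for non-Gaussian errors, does not respect the order of time.

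Here we prove local and global equivalence under the optimal condition $s>d/2$. The result holds in every dimension, for non-Gaussian errors, and for $\mu$ and $\sigma$ jointly. It covers (\ref{eq:ar}) as well as long-memory regressors, for which a second threshold appears. For a linear process with coefficients of order $j^{-\beta}$, $1/2<\beta<1$, equivalence holds if and only if
\[
s>\max\Big\{\frac12,\ \frac{1-\beta}{2\beta-1}\Big\}.
\]

The proof first replaces each observation by one whose log-likelihood is exactly quadratic, with a random information matrix. It then removes the data block by block, starting from the \emph{end} of the sample. The blocks already removed have become Gaussian noise, and this noise absorbs the random fluctuation of the information in the block before them. This backward replacement is the new step, and it is what makes feedback harmless. Several ingredients are borrowed. The embedding is the splitting scheme of Dubins (1968); Skorokhod embeddings were applied to autoregression by Neumann and Kreiss (1998) and Grama and Neumann (2006). Completing a martingale to a deterministic variance is a device of Bolthausen (1982). Square roots of random and expected covariances are compared in Eldan, Mikulincer and Zhai (2020), and a multiresolution treatment of random design is in Rei\ss\ (2008). Exchanging two halves of the sample is due to Nussbaum (1996), and the lower bounds adapt the sign-guessing problem of Brown and Zhang (1998).

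Section \ref{sec:main} states the results and Section \ref{sec:app} applies them to confidence bands. Sections \ref{sec:pf1} and \ref{sec:pf2} contain the proofs.

\section{Main results}\label{sec:main}

We begin with the model and the dependence conditions. Let $T=[0,1]^d$; other cubes are reduced to this one by rescaling. Let $\cK\subset\R^k$ be compact and convex, and let $\{p_t\}$ be a known family of densities with respect to a $\sigma$-finite measure $\nu$ on $\R$. Let $s_0$ be the largest integer below $s$. The norm $\|\theta\|_{C^s}$ is the largest of the supremum norms of the derivatives of order at most $s_0$ and the $(s-s_0)$-H\"older constants of those of order $s_0$. Write $\|\cdot\|_\infty$ for the supremum norm on $T$, and put
\[
\Theta=\{\theta:T\to\cK,\ \|\theta\|_{C^s}\le L\},\qquad
\Theta(\theta_0,r)=\{\theta\in\Theta:\|\theta-\theta_0\|_\infty\le r\}.
\]

The data are generated sequentially. The conditional law of $X_i$ given $(X_j,Y_j)_{j<i}$ does not depend on $\theta$; it may be degenerate, as in (\ref{eq:ar}). Given $X_i$ and the earlier observations, $Y_i$ has density $p_{\theta(X_i)}$ if $X_i\in T$, and a law free of $\theta$ otherwise. Let $\cE_n$ be the experiment of observing $(X_i,Y_i)_{i\le n}$. If the errors have a known density $g$, and $\mu,\sigma$ are known outside $T$, then (\ref{eq:model}) is the case
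\begin{equation}\label{eq:ls}
\theta=(\mu,\log\sigma),\qquad p_t(y)=e^{-t_2}g\big(e^{-t_2}(y-t_1)\big).
\end{equation}
When $\sigma$ is a known constant we take $\theta=\mu$. We shall use three conditions.

\medskip
(C1). The densities $p_t$, $t\in\cK$, are positive and distinct. The map $t\mapsto\sqrt{p_t}\in L^2(\nu)$ is twice continuously differentiable near $\cK$. The score $\ell_t=2\nabla\sqrt{p_t}/\sqrt{p_t}$ satisfies $\sup_{t\in\cK}\int|\ell_t|^up_t\,d\nu<\infty$ for all $u>0$, and $I(t)=\int\ell_t\ell_t^\top p_t\,d\nu$ is nonsingular on $\cK$.

\medskip
(C2). Under each $\theta$, the sequence $(X_i,Y_i)$ is adapted to a filtration $(\cF_i)_{i\ge0}$, and $Y_i$ has the conditional law described above also given $(\cF_{i-1},X_i)$. There are an integer $\tau\ge1$ and a constant $B$, both free of $\theta$, such that for $i>\tau$ the conditional law of $X_i$ given $\cF_{i-\tau}$ has on $T$ a density $f_i\le B$.

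\medskip
(C3). There are functions $f_\theta$ on $T$ with $1/B\le f_\theta\le B$ and $\|f_\theta-f_{\theta'}\|_\infty\le B\|\theta-\theta'\|_\infty$, and constants $q\ge1$ and $1/2\le H<1$, such that
\begin{equation}\label{eq:C3}
\E_\theta\Big\|\sum_{i=a+1}^{a+m}(f_i-f_\theta)\Big\|_\infty^q\le(Bm^H)^q
\qquad\text{for all }\theta\in\Theta,\ a\ge\tau,\ m\ge1.
\end{equation}

\subsection{Equivalence with white noise}

For a function $W$ on $T$ whose values are positive definite $k\times k$ matrices, let $\cG(W)$ be the experiment of observing
\[
dZ(x)=W(x)^{1/2}\theta(x)\,dx+d\mathbb B(x),\qquad x\in T,
\]
where $d\mathbb B$ is standard $\R^k$-valued white noise. We call $W$ the weight. The weight that matches one observation of the time series is
\[
W_\theta(x)=f_\theta(x)I(\theta(x)).
\]
By (C1) and (C3), $W_\theta$ is bounded and Lipschitz in $\theta$ for the supremum norm, and $W_\theta\ge4w_0\Id$ for some constant $w_0>0$.

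\begin{theorem}\label{th:local}
Assume \textup{(C1)--(C3)} and $s>d/2$. Let $\max(1/4,H-1/2)<a\le1/2$. Then, for some $c>0$,
\[
\sup_{\theta_0\in\Theta}\Delta\big(\cE_n,\cG(nW_{\theta_0});\Theta(\theta_0,n^{-a})\big)=O(n^{-c}).
\]
\end{theorem}

The weight depends on the unknown parameter, so the global Gaussian experiment $\cG_n^*$ has two stages. Put $r_n=(n^{-1}\log n)^{s/(2s+d)}$. First observe $Z_1$ from $\cG(nw_0\Id)$, and compute from it an estimate $\check\theta$ with finitely many values in $\Theta$ such that
\begin{equation}\label{eq:check}
\sup_{\theta\in\Theta}\P_\theta(\|\check\theta-\theta\|_\infty>Cr_n)\le C/n .
\end{equation}
Lemma \ref{le:pilot} supplies one. Then observe $\cG(nW_{\check\theta}-nw_0\Id)$ with independent noise. If $W_\theta=W$ does not depend on $\theta$, then $\cG_n^*$ is exactly equivalent to $\cG(nW)$, by sufficiency.

\begin{theorem}\label{th:global}
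Assume \textup{(C1)--(C3)} and
\begin{equation}\label{eq:cond}
s>\frac d2,\qquad H<\frac12+\frac{s}{2s+d}.
\end{equation}
Then $\Delta(\cE_n,\cG_n^*;\Theta)=O(n^{-c})$ for some $c>0$. If $H=1/2$ and \textup{(\ref{eq:C3})} holds for every $q$, with $B$ depending on $q$, then any $c<(2s-d)/(4s+2d)$ is allowed.
\end{theorem}

Independent regressors satisfy (C2) and (C3) as soon as their density is bounded above and below on $T$. So Theorem \ref{th:local} makes the time series locally equivalent to an i.i.d.\ sample with design density $f_{\theta_0}$ on $T$. If $f_\theta=f$ is free of $\theta$, Theorem \ref{th:global} makes it globally equivalent to an i.i.d.\ sample with design density $f$.

Some comments on the conditions are in order. For (\ref{eq:ls}), (C1) holds with normal, logistic and Student errors. It also holds for Poisson and Bernoulli responses with means in a compact subset of the interior of their range. Conditions (C2) and (C3) involve neither mixing coefficients nor exact stationarity. The sum in (\ref{eq:C3}) is the process $Q_n'$ of Liu and Wu (2010). Suppose that $d=1$ and that the regressor is one of their causal processes, independent of the errors. The proof of their Lemma 4.1 then gives (\ref{eq:C3}) with $q=2$. One can take $H=1/2$ under the conditions of their Theorem 2.2. Under those of their Theorem 2.1, one can take any $H$ for which their dependence measure satisfies $\mathcal Z_m=O(m^{2H})$.

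\subsection{Nonlinear autoregression}

\begin{theorem}\label{th:ar}
Consider \textup{(\ref{eq:model})}, \textup{(\ref{eq:ar})} and \textup{(\ref{eq:ls})}, where $X_1$ has a fixed law with $\E|X_1|<\infty$. Assume \textup{(C1)}, $\E\eta_1^2<\infty$, and that $g$ is continuously differentiable with $\sup_y\{g(y)+(1+|y|)|g'(y)|\}<\infty$. Outside $T$, let $\mu$ and $\log\sigma$ agree with known Lipschitz functions, where $\log\sigma$ is bounded and
\[
|\mu(x)|\le\varrho\max_j|x_j|+C\qquad\text{for some }0<\varrho<1.
\]
Then \textup{(C2)} and \textup{(C3)} hold with $H=1/2$ and every $q$, and $f_\theta$ is the stationary density. Hence Theorems \ref{th:local} and \ref{th:global} apply whenever $s>d/2$.
\end{theorem}

The same statement and proof apply when $\sigma$ is a known constant. No contraction is required on $T$, where $\mu$ and $\sigma$ need not even be Lipschitz if $d=1$.

\subsection{Sharpness and long-range dependence}

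Neither inequality in (\ref{eq:cond}) can be relaxed. The first is needed whatever the design.

\begin{theorem}\label{th:smooth}
Assume \textup{(C1)} and $s\le d/2$. Let $\theta_0$ be a constant function whose value is interior to $\cK$, with $\|\theta_0\|_{C^s}<L$. Then, for every $w>0$,
\[
\liminf_{n\to\infty}\delta\big(\cE_n,\cG(nw\Id);\Theta(\theta_0,n^{-1/2})\big)>0.
\]
\end{theorem}

Both $\cG(nW_{\theta_0})$ and $\cG_n^*$ are at least as informative as $\cG(nw_0\Id)$. So Theorems \ref{th:local} and \ref{th:global} fail for $s\le d/2$.

For the second inequality, let $d=1$ and
\begin{equation}\label{eq:lin}
X_i=\varepsilon_i+\sum_{j\ge1}a_j\varepsilon_{i-j},\qquad j^\beta a_j\to a_*>0,\quad 1/2<\beta<1.
\end{equation}
The $\varepsilon_i$ are i.i.d.\ with mean $0$ and variance $1$. Their density $f_\varepsilon$ is positive and bounded, with three bounded derivatives. Let $f$ be the density of $X_i$.

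\begin{theorem}\label{th:lrd}
Let $Y_i=\mu(X_i)+\eta_i$, where the $\eta_i$ are standard normal and independent of the process \textup{(\ref{eq:lin})}. Take $\theta=\mu$ and $\cK=[-L,L]$, and suppose that $f$ is not constant on $T$. Then $\Delta(\cE_n,\cG(nf);\Theta)\to0$ if and only if
\begin{equation}\label{eq:iff}
s>\max\{1/2,\ (1-\beta)/(2\beta-1)\}.
\end{equation}
\end{theorem}

Here $H=3/2-\beta$, and (\ref{eq:iff}) is (\ref{eq:cond}). For $\beta\ge3/4$ long memory costs nothing, while for $\beta<3/4$ it must be paid for with extra smoothness. The reason is that the amount of data in a region fluctuates by a relative amount $n^{H-1}$. This affects about $n^{1/(2s+1)}$ coordinates of $\mu$ at once, and it becomes visible when $n^{H-1}$ reaches the inverse square root of that number. The dichotomy of Liu and Wu (2010, Theorem 2.3) is different: it concerns the kernel density estimate and is governed by the bandwidth. Failure of (\ref{eq:iff}) does not imply that a particular band is invalid.

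\section{Application to simultaneous confidence bands}\label{sec:app}

By Theorem \ref{th:global}, every band in the Gaussian experiment has a counterpart for the time series, and conversely. The coverage probability and the law of the width change by $O(n^{-c})$, uniformly over $\Theta$. We give one such band, in a form that also applies when $W_\theta$ depends on $\theta$.

Let $n_0=\lceil n/\log n\rceil$. Let $\hat\theta$ be the estimate of Lemma \ref{le:pilot} based on the first $n_0$ observations, and put $\hat W=(n-n_0)W_{\hat\theta}$. Let $K$ be a Lipschitz kernel supported in $[-1,1]^d$ with integral one, and write $K_b(x)=b^{-d}K(x/b)$ and $T_b=[b,1-b]^d$. Denote by $\mu$ the first coordinate of $\theta$ and by $e_1$ the first unit vector. Define
\[
\varsigma(x)^2=\int K_b(x-y)^2\,e_1^\top\hat W(y)^{-1}e_1\,dy .
\]
Let $z_\alpha$ be the $(1-\alpha)$th quantile, given $\hat\theta$, of
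\begin{equation}\label{eq:sim}
\sup_{x\in T_b}\frac1{\varsigma(x)}\Big|\int K_b(x-y)\,e_1^\top\hat W(y)^{-1/2}\,d\mathbb B(y)\Big|,
\end{equation}
where $\mathbb B$ is independent of $\hat\theta$. This quantile can be simulated.

\begin{corollary}\label{cor:band}
Assume \textup{(C1)--(C3)} and \textup{(\ref{eq:cond})}. There is a randomized statistic $\widetilde Z$ for which the estimate $\widetilde\mu(x)=\int K_b(x-y)e_1^\top\hat W(y)^{-1/2}d\widetilde Z(y)$ satisfies
\[
\P_\theta\big(|\widetilde\mu(x)-K_b*\mu(x)|\le z_\alpha\varsigma(x)\text{ for all }x\in T_b\big)=1-\alpha+O(n^{-c}),
\]
uniformly over $\theta\in\Theta$, $0<\alpha<1$ and $0<b<1/2$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{pr:main} with $n_1=n$ and $r=C_1r_{n_0}$, together with Lemma \ref{le:pilot}. We obtain $\widetilde Z$ such that $(\hat\theta,\widetilde Z)$ is within $O(n^{-c})$ in total variation of $(\hat\theta,Z)$, where $dZ=\hat W^{1/2}\theta\,dx+d\mathbb B$. For the latter pair the coverage is exactly $1-\alpha$, because (\ref{eq:sim}) has a continuous distribution [Tsirelson (1975)].
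\end{proof}

If the moments of $K$ of orders $1,\ldots,s_0$ vanish, then $|K_b*\mu-\mu|\le C_KLb^s$. Adding this to the half-width gives an honest band for $\mu$ itself. The second coordinate of (\ref{eq:ls}) gives a band for the volatility in the same way, with no fourth moment of the errors.

As an example, take the discretized short-rate model studied by Liu and Wu (2010). It is a first-order autoregression, so Theorem \ref{th:ar} applies if it is mean reverting outside the interval of interest. Suppose that $g$ is symmetric with variance one, and let $I_g=\int(g')^2/g$. As $b\to0$,
\[
\varsigma(x)^2=(1+o_\P(1))\,\frac{\sigma(x)^2\int K^2}{nbf_\theta(x)I_g}.
\]
The Nadaraya--Watson band has the same expression with $I_g$ replaced by $1$, and $I_g>1$ unless $g$ is normal. For standardized Student errors with three degrees of freedom, $I_g=2$. The gain has a price: the new band is randomized, and it uses the error density and the map $\theta\mapsto f_\theta$.

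\section{Proofs of Theorems \ref{th:local} and \ref{th:global}}\label{sec:pf1}

Below, $n$ is large, and $C,c$ are positive constants that depend neither on $n$ nor on $\theta$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. Matrix inequalities refer to the semidefinite order.

Three standard facts are used, often conditionally on data already observed. Passing to a sufficient statistic gives an equivalent experiment. For two experiments on the same sample space, $\Delta$ is at most the largest total variation distance between corresponding laws. For two Gaussian shifts with identity covariance, that distance is at most the norm of the difference of the means.

We also use Freedman's inequality in the matrix form of Tropp (2011). Let $D_i$ be symmetric $D\times D$ martingale differences with $\|D_i\|\le R$, and let $\mathcal V$ be the sum of the conditional expectations of $D_i^2$. Then
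\begin{equation}\label{eq:freed}
\P\Big(\Big\|\sum_iD_i\Big\|\ge y,\ \|\mathcal V\|\le v\Big)\le2D\exp\Big(-\frac{y^2}{2v+2Ry/3}\Big).
\end{equation}

Both theorems follow from one proposition. Let $0\le n_0<n_1\le n$. The \emph{initial data} $\cO$ consist of the first $n_0$ observations and possibly an auxiliary observation. The law of the latter may depend on $\theta$, but it is independent of the time series. Let $\hat\theta$ be a function of $\cO$ with finitely many values in $\Theta$. In experiment $\mathcal A$ we observe $\cO$ and $(X_i,Y_i)_{n_0<i\le n_1}$. In experiment $\mathcal B$ we observe $\cO$ and then $\cG((n_1-n_0)W_{\hat\theta})$. Put
\[
\gamma_n(r)=r^{1-d/(2s)}+n^{1/2}r^2+n^{H-1/2}r .
\]

\begin{proposition}\label{pr:main}
Assume \textup{(C1)--(C3)} and $s>d/2$. Let $0<\epsilon<1/20$, $n^{-1/2}\le r\le n^{-1/4}$ and $\Theta'\subset\Theta$. Put $\pi_n=\sup_{\theta\in\Theta'}\P_\theta(\|\hat\theta-\theta\|_\infty>r)$. Then
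\[
\Delta(\mathcal A,\mathcal B;\Theta')\le C_\epsilon\big\{n^{5\epsilon}\gamma_n(r)+(n^{-q\epsilon}+\pi_n)\log n\big\},
\]
and the bound is attained by kernels that leave $\cO$ unchanged.
\end{proposition}

\begin{lemma}\label{le:pilot}
Under \textup{(C1)--(C3)}, there is an estimate $\hat\theta$ in $\cE_n$, with finitely many values in $\Theta$, such that for some $C_1$,
\[
\sup_{\theta\in\Theta}\P_\theta(\|\hat\theta-\theta\|_\infty>C_1r_n)\le C(n^{-1}+n^{-q(1-H)}).
\]
There is also an estimate $\check\theta$ in $\cG(nw_0\Id)$ satisfying \textup{(\ref{eq:check})}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:local}]
Apply Proposition \ref{pr:main} with $n_0=0$, $n_1=n$, $\hat\theta=\theta_0$, $r=n^{-a}$ and $\Theta'=\Theta(\theta_0,r)$. Then $\pi_n=0$, and $\gamma_n(r)$ is bounded by a negative power of $n$. It remains to take $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
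Let $m=\lfloor n/2\rfloor$, and let $\hat\theta$ be the estimate of Lemma \ref{le:pilot} based on $\cE_m$. Take $r=Cr_n$ with $C$ large. By (\ref{eq:cond}), $\gamma_n(r)=O(n^{-c})$. Proposition \ref{pr:main} shows that $\cE_n$ is within $O(n^{-c})$ of $\cE_m$ followed by $\cG((n-m)W_{\hat\theta})$.

By sufficiency, white noise with weight $W'+W''$ is equivalent to two independent white noises with weights $W'$ and $W''$. So we may split the Gaussian part into $Z_1$, with weight $nw_0\Id$, and $Z_2$, with weight
\[
W'=(n-m)W_{\hat\theta}-nw_0\Id\ \ge\ nw_0\Id .
\]
Note that $Z_1$ is independent of $\cE_m$. Compute $\check\theta$ from $Z_1$ and put $W''=(n-m)W_{\check\theta}-nw_0\Id$. Suppose that both estimates are within $r$ of $\theta$. Then $\|(W')^{1/2}-(W'')^{1/2}\|\le Cn^{1/2}r$ on $T$. After centering at the known function $\check\theta$, the drifts for the weights $W'$ and $W''$ therefore differ by at most $Cn^{1/2}r^2$. Hence $W'$ can be replaced by $W''$ at a cost $O(n^{-c})$.

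The pair $(Z_1,Z_2)$ is now independent of $\cE_m$. Apply Proposition \ref{pr:main} again, with this pair as the auxiliary observation, $n_0=0$, $n_1=m$, and the estimate $\check\theta$. This replaces $\cE_m$ by $\cG(mW_{\check\theta})$. Merging the latter with $Z_2$ gives $\cG_n^*$.

If $H=1/2$, then $\gamma_n(r)$ is of order $n^{-(2s-d)/(4s+2d)}$ up to logarithms. The last assertion follows by taking $\epsilon$ small and then $q$ large.
\end{proof}

\subsection{Proof of Proposition \ref{pr:main}}

Put $M=n^\epsilon$ and $\gamma_n=\gamma_n(r)$. Let $\Omega_\theta$ be the event $\{\|\hat\theta-\theta\|_\infty\le r\}$. We need two lemmas, which are proved in Section \ref{sec:lemmas}.

\begin{lemma}\label{le:embed}
For each $t\in\cK$ there is a law $Q^t$ of a triple $(Y,\zeta,V)$, with $\zeta\in\R^k$ and $V$ a symmetric $k\times k$ matrix, that has the following properties.

\textup{(i)} $Y$ has density $p_t$, $|\zeta|\le M$, $0\le V\le M^3\Id$ and $\|\E V-I(t)\|\le Cn^{-2}$.

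\textup{(ii)} For every $a\in\R^k$, the variable $L_a=\exp(a^\top\zeta-a^\top Va/2)$ has mean one.

\textup{(iii)} If $t'\in\cK$ and $|a|\le1/M$, then in $L^2(Q^t)$,
\[
\big\|\{p_{t'}(Y)/p_t(Y)\}^{1/2}-L_a^{1/2}\big\|_2\le C\big(|t'-t|^2+|t'-t-a|+M^3|a|^2+n^{-2}\big).
\]
\end{lemma}

\begin{lemma}\label{le:root}
Let $\rho\ge1$. Let $J$ and $R$ be symmetric matrices with $J\ge16\rho^2\Id$ and $|v^\top Rv|\le\rho|v|\,|J^{1/2}v|$ for all $v$. Then $J-R\ge\frac34J$ and
\[
\|(J-R)^{1/2}-J^{1/2}\|\le\rho\{2+\log(1+\|J\|)\}.
\]
\end{lemma}

\medskip\noindent\emph{Step 1. Coordinates.}
Let $\mathcal S_j$ be the space of functions on $T$ that are polynomials of degree at most $s_0$ on each dyadic cube of side $2^{-j}$, and let $\mathcal S_{-1}=\{0\}$. Let $\Pi_j$ be the $L^2$ projection on $\mathcal S_j$. Rescaling each cube and using Taylor's formula, we get
\[
\|\Pi_jh\|_\infty\le C\|h\|_\infty,\qquad\|h-\Pi_jh\|_\infty\le C2^{-js}\|h\|_{C^s}.
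\]
Any orthonormal basis $(\chi_{jl})_l$ of $\mathcal S_j\ominus\mathcal S_{j-1}$ satisfies $\sum_l\chi_{jl}(x)^2\le C2^{jd}$. Let $j_n$ be the least $j$ with $2^{-js}\le n^{-2}$, and set
\[
\kappa=n^{H-1/2}+n^{1/2}r\ge1,\qquad\omega_j=2^{jd/2}+\kappa .
\]
Put $h=\theta-\hat\theta$. Let $\vartheta\in\R^D$ list the coefficients $\omega_j\int h\chi_{jl}$, $j\le j_n$, of all $k$ coordinates of $h$. Here $D\le n^C$. Let $\Psi(x)$ be the $k\times D$ matrix, with nonzero entries $\chi_{jl}(x)/\omega_j$, for which $\Psi(x)\vartheta=\Pi_{j_n}h(x)$. Set $\Psi=0$ outside $T$. Then
\begin{equation}\label{eq:psi}
\|\Psi(x)\|^2\le C\log n,\qquad\int_T|\Psi v|^2\le\kappa^{-2}|v|^2,\qquad\|h-\Psi\vartheta\|_\infty\le Cn^{-2}.
\end{equation}
Since $s>d/2$, on $\Omega_\theta$ we have
\begin{equation}\label{eq:theta}
|\vartheta|^2\le C\sum_{j\ge0}2^{jd}\min(r^2,2^{-2js})+C\kappa^2r^2\le C\gamma_n^2 .
\end{equation}
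Define $\Sigma=\int_T\Psi^\top W_{\hat\theta}\Psi$. Then $v^\top\Sigma v\asymp\int_T|\Psi v|^2$ and $\|\Sigma\|\le C$.

\medskip\noindent\emph{Step 2. A quadratic likelihood.}
Fix a finite $n^{-2}$-net of $\cK$, and let $t(x)$ be a point of it nearest to $\hat\theta(x)$. If $n_0<i\le n_1$ and $X_i\in T$, attach to $Y_i$ a pair $(\zeta_i,V_i)$ drawn from the conditional law under $Q^{t(X_i)}$ given $Y=Y_i$. If $X_i\notin T$, put $\zeta_i=0$ and $V_i=0$. This randomization is free of $\theta$, so the enlarged experiment $\widetilde{\mathcal A}$ is equivalent to $\mathcal A$. In it, given the past and $X_i=x\in T$, the triple $(Y_i,\zeta_i,V_i)$ has density $p_{\theta(x)}(Y)/p_{t(x)}(Y)$ with respect to $Q^{t(x)}$.

Define an experiment $\mathcal Q$ by replacing this density with $L_{\Psi(x)\vartheta}$. The law of $\cO$, the conditional laws of the regressors and the responses outside $T$ are left as they were. By Lemma \ref{le:embed}(ii), the conditional laws given $\cO$ are well defined for every $\vartheta\in\R^D$.

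On $\Omega_\theta$, apply Lemma \ref{le:embed}(iii) with $t=t(x)$, $t'=\theta(x)$ and $a=\Psi(x)\vartheta$. We have $|a|+|t'-t|\le Cr$ and $|t'-t-a|\le Cn^{-2}$. So the two conditional laws are within Hellinger distance $CM^3r^2$, uniformly in $x$. Integrating out the observations one at a time, we find that the Hellinger affinity given $\cO$ is at least $(1-CM^6r^4)^n$. Hence the laws in $\widetilde{\mathcal A}$ and $\mathcal Q$ are within total variation distance
\begin{equation}\label{eq:tv}
CM^3n^{1/2}r^2+\pi_n\le CM^3\gamma_n+\pi_n .
\end{equation}

Put $G_i=\Psi(X_i)^\top V_i\Psi(X_i)$, so that $0\le G_i\le M^4\Id$. In $\mathcal Q$, the conditional likelihood ratio of a stretch of observations, relative to $\vartheta=0$, is
\begin{equation}\label{eq:lik}
\exp(\vartheta^\top S-\vartheta^\top A\vartheta/2),\qquad S=\sum_i\Psi(X_i)^\top\zeta_i,\quad A=\sum_iG_i,
\end{equation}
the sums being over the stretch. This remains true if the stretch ends at a bounded stopping time.

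\medskip\noindent\emph{Step 3. Blocks.}
Let $m_0=n_1-n_0$ and $m_j=\lfloor m_{j-1}/2\rfloor$, until $m_N=0$. Then $N\le C\log n$. Block $j$ consists of the indices $n_1-m_{j-1}<i\le n_1-m_j$, so $m_j$ observations come after it. Let $A_j$ be the sum of the $G_i$ over block $j$, and put
\[
\rho=M^4,\qquad J_j=m_j\Sigma+16\rho^2\Id,\qquad R_j=A_j-(m_{j-1}-m_j)\Sigma .
\]
Thus $J_{j-1}-A_j=J_j-R_j$. Since $m_{j-1}-m_j\le m_j+1$, we also have $(m_{j-1}-m_j)\Sigma\le J_j$. The next lemma is proved in Section \ref{sec:lemmas} as well.

\begin{lemma}\label{le:conc}
For each $j$, the probability in $\widetilde{\mathcal A}$ that $\Omega_\theta$ occurs and
\begin{equation}\label{eq:good}
|v^\top R_jv|\le\rho|v|\,|J_j^{1/2}v|\qquad\text{for all }v
\end{equation}
fails is at most $C(M^{-q}+n^{-1})$.
\end{lemma}

Let $\Omega_{\theta,j}$ be the event that both $\Omega_\theta$ and (\ref{eq:good}) hold. By (\ref{eq:tv}), in $\mathcal Q$ its complement has probability at most
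\begin{equation}\label{eq:bad}
C(M^{-q}+M^3\gamma_n+\pi_n).
\end{equation}

\medskip\noindent\emph{Step 4. Backward replacement.}
Let $\cH_j$ be the following experiment. We observe $\cO$ and the first $j$ blocks of $\mathcal Q$, and then
\[
J_j^{1/2}\vartheta+\xi,\qquad\xi\sim N(0,\Id)\text{ independent of the rest}.
\]
We shall prove that
\begin{equation}\label{eq:step}
\Delta(\cH_j,\cH_{j-1};\Theta')\le C(M^4\gamma_n\log n+M^{-q}+\pi_n).
\end{equation}

Introduce an intermediate experiment $\cH_j'$. Observe $\cO$ and the first $j-1$ blocks. Go through block $j$, and take each new observation only if the sum $A$ of the $G_i$ collected so far in this block satisfies $J_{j-1}-A\ge M^4\Id$; otherwise stop. Let $S$ and $A$ now denote the sums in (\ref{eq:lik}) over the part of block $j$ that was observed. Since $G_i\le M^4\Id$, we always have $J_{j-1}-A\ge0$. Finally, observe $\xi'=(J_{j-1}-A)^{1/2}\vartheta+\xi$.

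We first compare $\cH_j'$ with $\cH_j$. On $\Omega_{\theta,j}$, Lemma \ref{le:root} gives $J_{j-1}-A_j=J_j-R_j\ge\frac34J_j\ge M^4\Id$. So there is no early stop, and the two experiments differ only in the mean of the final Gaussian vector. By Lemma \ref{le:root} and (\ref{eq:theta}), these means differ by
\[
|\{(J_j-R_j)^{1/2}-J_j^{1/2}\}\vartheta|\le CM^4\gamma_n\log n .
\]
Together with (\ref{eq:bad}), this bounds $\Delta(\cH_j,\cH_j';\Theta')$ by the right side of (\ref{eq:step}).

Next we show that $\cH_j'$ is exactly equivalent to $\cH_{j-1}$. Condition on $\cO$ and the first $j-1$ blocks. By (\ref{eq:lik}), the likelihood ratio of the remaining data in $\cH_j'$, relative to $\vartheta=0$, equals
\[
\exp(\vartheta^\top U-\vartheta^\top J_{j-1}\vartheta/2),\qquad U=S+(J_{j-1}-A)^{1/2}\xi' .
\]
The random matrix $A$ has cancelled from the quadratic term, so $U$ is conditionally sufficient. Under $\vartheta=0$ this ratio has conditional mean one for every $\vartheta\in\R^D$. That identifies the conditional Laplace transform of $U$ and shows that $U\sim N(0,J_{j-1})$. Under $\vartheta$, therefore, $J_{j-1}^{-1/2}U$ has conditional law $N(J_{j-1}^{1/2}\vartheta,\Id)$. This is the final observation of $\cH_{j-1}$, and (\ref{eq:step}) follows.

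\medskip\noindent\emph{Step 5. The two ends.}
The experiment $\cH_N$ is $\mathcal Q$ together with $4\rho\vartheta+\xi$. Replacing this vector by pure noise costs at most $CM^4\gamma_n+\pi_n$, by (\ref{eq:theta}).

At the other end, $\|J_0^{1/2}-(m_0\Sigma)^{1/2}\|\le4\rho$. At the same cost, we may replace the Gaussian vector of $\cH_0$ by $(m_0\Sigma)^{1/2}\vartheta+\xi$. By sufficiency, this is equivalent to white noise with drift $(m_0W_{\hat\theta})^{1/2}\Psi\vartheta$. By (\ref{eq:psi}), replacing $\Psi\vartheta$ with $h$ costs $O(n^{-3/2})$. Adding the known drift $(m_0W_{\hat\theta})^{1/2}\hat\theta$ then gives $\mathcal B$.

Now sum (\ref{eq:step}) over $j$ and add (\ref{eq:tv}). None of the kernels used alters $\cO$, so the proposition is proved. \qed

\subsection{Proofs of Lemmas \ref{le:pilot}--\ref{le:conc}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{le:pilot}]
We first find a bounded vector function $\psi$ such that $\mathsf m(t)=\int\psi p_t\,d\nu$ satisfies
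\begin{equation}\label{eq:bilip}
|\mathsf m(t)-\mathsf m(t')|\ge c_1|t-t'|\qquad\text{for }t,t'\in\cK .
\end{equation}
By (C1), $\mathsf m$ is twice continuously differentiable for every bounded $\psi$. For $t_0\in\cK$, take $\psi$ to be $\ell_{t_0}$ truncated at a high level. Then $\mathsf m'(t_0)$ is nonsingular, so (\ref{eq:bilip}) holds near $(t_0,t_0)$. For $t_0\ne t_0'$, the indicator of a suitable set gives (\ref{eq:bilip}) near $(t_0,t_0')$. Cover $\cK\times\cK$ by finitely many of these neighborhoods and stack the functions.

Partition $T$ into equal cubes $Q$ of side $l\asymp r_n^{1/s}$. Let $\hat\theta$ minimize
\[
\mathcal D(\theta')=\max_Q\Big|\sum_{i\le n:\,X_i\in Q}\{\psi(Y_i)-\mathsf m(\theta'(X_i))\}\Big|
\]
over a finite $n^{-1}$-net of $\Theta$ in the supremum norm. Let $N_Q$ be the number of $X_i$ in $Q$.

By (\ref{eq:C3}), outside an event of probability $Cn^{-q(1-H)}$ we have $\sum_{\tau<i\le n}\int_Qf_i\asymp nl^d$ for all $Q$. Along each residue class modulo $\tau$, the variables $1\{X_i\in Q\}-\int_Qf_i$ are martingale differences with conditional variance at most $Bl^d$. Since $nl^d/\log n\to\infty$, (\ref{eq:freed}) gives $N_Q\asymp nl^d$ for all $Q$, outside a further event of probability $C/n$. The summands in $\mathcal D(\theta)$ are bounded martingale differences with total conditional variance at most $CN_Q$. So $\mathcal D(\theta)\le C(nl^d\log n)^{1/2}$, again outside an event of probability $C/n$. As $\mathcal D(\hat\theta)\le\mathcal D(\theta)+C$, we conclude that
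\begin{equation}\label{eq:cell}
\Big|\sum_{X_i\in Q}\{\mathsf m(\theta(X_i))-\mathsf m(\hat\theta(X_i))\}\Big|\le C(nl^d\log n)^{1/2}\le CN_Qr_n\qquad\text{for all }Q .
\end{equation}

Let $h=\theta-\hat\theta$, and let $u=\|h\|_\infty$ be attained at a point $x_0$ in the closure of $Q$. Put $s_1=\min(s,1)$. The interpolation inequality for H\"older norms gives
\[
|h(x)-h(x_0)|\le Cu^{1-s_1/s}l^{s_1}\le Cu(r_n/u)^{s_1/s}\qquad\text{for }x\in Q .
\]
Write $\mathsf m(\theta(x))-\mathsf m(\hat\theta(x))=\Lambda(x)h(x)$, where $\Lambda(x)=\int_0^1\mathsf m'(\hat\theta(x)+yh(x))\,dy$. The matrix $\Lambda$ is bounded and varies by $O(l^{s_1})$ on $Q$. If $u>C_1r_n$ with $C_1$ large, every summand in (\ref{eq:cell}) is therefore within $c_1u/2$ of $\Lambda(x_0)h(x_0)$. That vector has length at least $c_1u$, by (\ref{eq:bilip}). So (\ref{eq:cell}) gives $c_1u/2\le Cr_n$, a contradiction for large $C_1$.

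For $\check\theta$, minimize $\max_Q|(nw_0)^{-1/2}Z_1(Q)-\int_Q\theta'|$ over the same net. Gaussian tail bounds give $|\int_Q(\theta-\check\theta)|\le Cl^dr_n$ for all $Q$, with probability $1-O(1/n)$. The preceding paragraph then applies with $\mathsf m(t)=t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:embed}]
Under $p_t$ the score is centered. Truncate it at $M/2$ and recenter. Then take the conditional expectation $\bar\ell$ with respect to a sufficiently fine finite partition of $\R$ into sets of positive probability. By the moment condition in (C1), this yields a centered function with $|\bar\ell|\le M$ and $\|\bar\ell-\ell_t\|_2\le Cn^{-2}$.

Reveal the cell of the partition by finitely many successive splits into two parts. The conditional means of $\bar\ell$ form a martingale started at $0$. At each split it moves from its current value $z$ to one of two points $z',z''$, and $z$ lies on the segment between them. Realize this move by running a standard Brownian motion along the segment until it hits an end point. The hitting probabilities are the correct ones, because both processes are martingales. If $z'=z''$, choose the part by an independent coin. After the last split, draw $Y$ from $p_t$ conditioned on the cell reached. Then $Y$ has density $p_t$.

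We have constructed a martingale $\zeta_u=\int_0^{u\wedge U}e_v\,dB_v$, where $B$ is a scalar Brownian motion, the $e_v$ are predictable unit vectors, and $U$ is the total duration. It satisfies $|\zeta_u|\le M$ and $\zeta_U=\bar\ell(Y)$. Since $|\zeta_u|^2-u\wedge U$ is a martingale, the conditional mean of $(U-u)^+$ at time $u$ is at most $M^2$. Hence $\P(U>u+2M^2)\le\P(U>u)/2$, and $\P(U>M^3)\le2^{1-M/2}$. Put
\[
\zeta=\zeta_{M^3},\qquad V=\int_0^{U\wedge M^3}e_ve_v^\top\,dv .
\]
Then $\|\zeta-\ell_t(Y)\|_2\le Cn^{-2}$ and $\E V=\E\zeta\zeta^\top$, which gives (i). Novikov's criterion gives (ii). For (iii), combine the three bounds
\begin{align*}
\big\|(p_{t'}/p_t)^{1/2}-1-(t'-t)^\top\ell_t/2\big\|_2&\le C|t'-t|^2,\\
\|(t'-t)^\top\ell_t-a^\top\zeta\|_2&\le C|t'-t-a|+Cn^{-2},\\
|L_a^{1/2}-1-a^\top\zeta/2|&\le CM^3|a|^2 .
\end{align*}
The first is Taylor's formula in $L^2(\nu)$, and the last uses $|a^\top\zeta|\le1$.
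\end{proof}

\begin{proof}[Proof of Lemma \ref{le:root}]
Since $|v|\le|J^{1/2}v|/(4\rho)$, we have $\pm R\le J/4$. For $z>0$, write $J_z=J+z\Id$ and $R_z=J_z^{-1/2}RJ_z^{-1/2}$. The product $|v|\,|J^{1/2}v|$ is at most $z^{-1/2}v^\top J_zv$, and also at most $\|J\|^{1/2}z^{-1}v^\top J_zv$. Therefore
\[
\|R_z\|\le\min\{1/4,\ \rho z^{-1/2},\ \rho\|J\|^{1/2}z^{-1}\}.
\]
It follows that
\[
\|(J_z-R)^{-1}-J_z^{-1}\|=\big\|J_z^{-1/2}\{(\Id-R_z)^{-1}-\Id\}J_z^{-1/2}\big\|\le2\|R_z\|/(1+z).
\]
The integral representation of the square root gives
\[
J^{1/2}-(J-R)^{1/2}=\frac1\pi\int_0^\infty z^{1/2}\{(J_z-R)^{-1}-J_z^{-1}\}\,dz .
\]
The norm of the right side is at most $\rho\int_0^\infty\min\{1,(\|J\|/z)^{1/2}\}(1+z)^{-1}dz$. Splitting this integral at $z=\|J\|$ gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:conc}]
Enlarge $\cF_i$ by the auxiliary observation and by the independent variables used to generate $(\zeta_u,V_u)$, $u\le i$. This does not change the conditional laws in (C2). We work on $\Omega_\theta\in\cF_{n_0}$ and write $J=J_j$.

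The indices $i\le n_0+\tau$ contribute at most $CM^4|v|^2\le C|v|\,|J^{1/2}v|$ to $|v^\top R_jv|$. All sums below run over the other indices of block $j$. Let $m$ be their number, so that $m\Sigma\le J$. Put $\bar G_i=\E(G_i\mid\cF_{i-\tau})$. Then
\[
\bar G_i=\int_T\Psi(x)^\top\bar V(x)\Psi(x)f_i(x)\,dx,
\]
where $\bar V(x)$ is the mean of $Vp_{\theta(x)}(Y)/p_{t(x)}(Y)$ under $Q^{t(x)}$. By Lemma \ref{le:embed}(i) and the bound $\int|p_{\theta(x)}-p_{t(x)}|\,d\nu\le Cr$, we have
\[
\|\bar V(x)-I(\hat\theta(x))\|\le CM^3r\le C .
\]
In particular, $\bar G_i\le C\Sigma$.

\emph{The predictable part.} By (\ref{eq:C3}), $\|\sum(f_i-f_\theta)\|_\infty\le Mm^H$ outside an event of probability $CM^{-q}$. Since also $\|f_\theta-f_{\hat\theta}\|_\infty\le Br$, we then have
\[
\Big|v^\top\Big(\sum\bar G_i-m\Sigma\Big)v\Big|\le CM^3(m^H+mr)\int_T|\Psi v|^2 .
\]
Now $m^H+mr\le m^{1/2}\kappa$, and (\ref{eq:psi}) gives $\int_T|\Psi v|^2\le C\kappa^{-1}|v|(v^\top\Sigma v)^{1/2}$. So the right side is at most $CM^3|v|\,|J^{1/2}v|$.

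\emph{The martingale part.} Let $z\ge16\rho^2$ and $\Gamma=(J+z\Id)^{-1/2}$. Along each residue class modulo $\tau$, the matrices $\Gamma(G_i-\bar G_i)\Gamma$ are martingale differences of norm at most $M^4/z$. Their conditional second moments add up to at most
\[
(M^4/z)\,\Gamma\Big(\sum\bar G_i\Big)\Gamma\le C(M^4/z)\Id .
\]
By (\ref{eq:freed}) and $D\le n^C$, outside an event of probability $n^{-2}$,
\begin{equation}\label{eq:z}
\Big\|\Gamma\sum(G_i-\bar G_i)\Gamma\Big\|\le CM^2(z^{-1}\log n)^{1/2}.
\end{equation}
Impose (\ref{eq:z}) for the $O(\log n)$ values $z=16\rho^22^u\le\|J\|$, $u=0,1,\ldots$\,. For a unit vector $v$, choose among them the one with $z\le v^\top Jv<2z$. Then (\ref{eq:z}) yields
\[
\Big|v^\top\sum(G_i-\bar G_i)v\Big|\le CM^2(z^{-1}\log n)^{1/2}(v^\top Jv+z)\le CM^2(\log n)^{1/2}|J^{1/2}v| .
\]
The three contributions add up to at most $M^4|v|\,|J^{1/2}v|$ for large $n$.
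\end{proof}

\section{Proofs of Theorems \ref{th:ar}--\ref{th:lrd}}\label{sec:pf2}

\begin{proof}[Proof of Theorem \ref{th:ar}]
Let $P_\theta$ be the transition kernel of the chain $(X_i)$, and let $k_\theta(x\mid z)$ be its $d$-step density. This density is a product of $d$ factors of the form (\ref{eq:ls}). For $x\in T$ and $z$ in a bounded set, it is bounded below uniformly in $\theta$. Put $\lambda=\varrho^{1/d}$ and $v(x)=\max_j\lambda^{j-1}|x_j|$. Then
\[
v(X_{i+1})\le\lambda v(X_i)+C(1+|\eta_i|),
\]
so $P_\theta v\le\lambda v+C$ and $\sup_{i,\theta}\E_\theta v(X_i)<\infty$.

We use Harris' theorem as stated by Hairer and Mattingly (2011). A drift inequality of this form and a minorization on a large sublevel set of $v$ imply geometric convergence in $(1+v)$-weighted total variation, with constants that depend only on those in the two hypotheses. Applied to $P_\theta^d$, it gives an invariant law $\pi_\theta$ with $\pi_\theta v\le C$, and
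\begin{equation}\label{eq:harris}
\|P_\theta^j(z,\cdot)-\pi_\theta\|_{\rm TV}\le C\lambda_1^j(1+v(z))
\end{equation}
for some $\lambda_1<1$, uniformly in $\theta$.

Take $\cF_i=\sigma(X_1,Y_1,\ldots,Y_i)$ and $\tau=d+1$. Then $f_i=k_\theta(\cdot\mid X_{i-d})$, and the stationary density is $f_\theta=\int k_\theta(\cdot\mid z)\pi_\theta(dz)$. For fixed $z$, each intermediate state on the way from $z$ to $x$ lies in $T$ either for all $x\in T$ or for none. By the assumptions on $g$, the function $k_\theta(\cdot\mid z)$ is therefore bounded on $T$, H\"older of order $s_1=\min(s,1)$ there, and Lipschitz in $\theta$. All of this holds uniformly in $z$. This proves (C2) and the upper bound on $f_\theta$. The lower bound follows because $\pi_\theta$ gives mass at least $1/2$ to a fixed bounded set.

The kernels $P_\theta$ and $P_{\theta'}$ differ only at states in $T$. By (C1), $\E\eta_1^2<\infty$ and the Cauchy--Schwarz inequality, $\int(1+|y|)|p_t-p_{t'}|\,dy\le C|t-t'|$ on $\cK$. So the signed measure $\pi_{\theta'}(P_\theta-P_{\theta'})$ has total mass zero and weighted norm at most $C\|\theta-\theta'\|_\infty$. The identity
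\[
\pi_\theta-\pi_{\theta'}=\sum_{j\ge0}\pi_{\theta'}(P_\theta-P_{\theta'})P_\theta^j
\]
and (\ref{eq:harris}) give $\|\pi_\theta-\pi_{\theta'}\|_{\rm TV}\le C\|\theta-\theta'\|_\infty$. Hence $f_\theta$ is Lipschitz in $\theta$.

It remains to prove (\ref{eq:C3}). Let $q\ge2$, let $F$ be bounded, and let $\E_i$ denote conditional expectation given $X_1,\ldots,X_i$. By (\ref{eq:harris}), $\|\E_iF(X_{i+j})-\pi_\theta F\|_q\le C\lambda_1^{j/q}\sup|F|$. Write
\[
F(X_i)-\pi_\theta F=\sum_{j=0}^{i-2}(\E_{i-j}-\E_{i-j-1})F(X_i)+\{\E_1F(X_i)-\pi_\theta F\},
\]
and apply Burkholder's inequality for each fixed $j$. This shows that a sum of $m$ consecutive terms $F(X_i)-\pi_\theta F$ has $L^q$ norm at most $C_qm^{1/2}\sup|F|$. Take $F=k_\theta(x\mid\cdot)$, and then $F=k_\theta(x\mid\cdot)-k_\theta(x'\mid\cdot)$, for which $\sup|F|\le C|x-x'|^{s_1}$. Kolmogorov's continuity criterion gives (\ref{eq:C3}) with $H=1/2$ for all $q>d/s_1$, and hence for all $q$.
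\end{proof}

In the last two proofs, $\Phi$ is the standard normal distribution function. Also, $\chi$ is a fixed nonzero smooth function with $0\le\chi\le1$ and support inside the open unit cube.

\begin{proof}[Proof of Theorem \ref{th:smooth}]
Divide $T$ into $m$ equal cubes, where $m/n\to\Lambda>2$. Let $\chi_j$ be $\chi$ rescaled to the $j$th cube. For $\epsilon\in\{-1,1\}^m$, put
\[
\theta_\epsilon=\theta_0+a\sum_j\epsilon_j\chi_je_1,\qquad a=c_2m^{-1/2}.
\]
Since $s\le d/2$, these functions lie in $\Theta(\theta_0,n^{-1/2})$ if $c_2$ is small; $c_2$ does not depend on $\Lambda$. Give $\epsilon$ the uniform prior, and call a guess $\hat\epsilon\in\{-1,1\}^m$ successful if $\sum_j\hat\epsilon_j\epsilon_j>0$.

In $\cG(nw\Id)$ the signs can be guessed independently, each with success probability $\Phi(cn^{1/2}/m)$. By the central limit theorem, the probability of a successful guess tends to $\Phi(c_3\Lambda^{-1/2})$, where $c_3>0$ does not depend on $\Lambda$.

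In $\cE_n$ the likelihood factorizes over the cubes, because the conditional laws of the regressors are free of $\theta$. So the signs are independent under the posterior. Let $u_j$ be their posterior means. At most $n$ of the $u_j$ are nonzero. Each observation updates at most one of them, by a martingale increment. Suppose that the relevant sign currently has probability $y$ of being positive, and let $p_+,p_-$ be the two possible densities of the response. The conditional variance of the increment is
\[
4y^2(1-y)^2\int\frac{(p_+-p_-)^2}{yp_++(1-y)p_-}\,d\nu\le8\int(\sqrt{p_+}-\sqrt{p_-})^2\,d\nu\le Ca^2 .
\]
Thus $\E\sum u_j^2\le Cna^2$, and by the Cauchy--Schwarz inequality, $\E\sum|u_j|\le Cnm^{-1/2}$.

Given the data, $\sum\hat\epsilon_j\epsilon_j$ is a sum of independent signs. Its mean is at most $\sum|u_j|$ and its variance is at least $m-n\ge m/2$. By the Berry--Esseen theorem, every guess succeeds with probability at most
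\[
1/2+Cm^{-1/2}\E\sum|u_j|+o(1)\le1/2+C/\Lambda+o(1).
\]
For large $\Lambda$ we have $1/2+C/\Lambda<\Phi(c_3\Lambda^{-1/2})$. The difference between the two success probabilities is a lower bound for the deficiency.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lrd}]
Let $\cF_i=\sigma(\varepsilon_j,\eta_j:j\le i)$, $\tau=1$ and $H=3/2-\beta$. Put $X_i^\circ=X_i-\varepsilon_i$, so that $f_i(x)=f_\varepsilon(x-X_i^\circ)$. Lemma 4.1 of Liu and Wu (2010) and its proof give
\begin{equation}\label{eq:lw}
\E\Big\|\sum_{i=1}^n(f_i-f)\Big\|_\infty^2=O(n^{2H}),\qquad
\Big\|\sum_{i=1}^n(f_i-f)+f'\sum_{i=1}^nX_i^\circ\Big\|_\infty=o_\P(n^H).
\end{equation}
Moreover, $n^{-H}\sum_{i\le n}X_i^\circ$ converges in law to a nondegenerate centered normal variable [Ibragimov and Linnik (1971), Theorem 18.6.5]. By stationarity and the first bound in (\ref{eq:lw}), (C3) holds with $q=2$ and $W_\theta=f$. Theorem \ref{th:global} now shows that (\ref{eq:iff}) is sufficient. Theorem \ref{th:smooth} shows that $s>1/2$ is necessary.

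Suppose then that $s\le(1-\beta)/(2\beta-1)$, or equivalently, $H\ge1-1/(4s+2)$. Choose an interval in $T$ on which $f'$ has constant sign and is bounded away from zero. Divide it into $m=\lceil n^{1/(2s+1)}\rceil$ equal parts, with rescaled bumps $\chi_j$. Put $\mu_\epsilon=a\sum\epsilon_j\chi_j$, where $a=c_2m^{-s}$ and $c_2$ is small, and give $\epsilon$ the uniform prior. Note that $a^2\asymp m/n$. Define
\[
K_j=a^2\sum_i\chi_j(X_i)^2,\qquad\bar K_j=na^2\int\chi_j^2f\asymp1,
\]
and let $b_j=\Phi(K_j^{1/2})$, $\bar b_j=\Phi(\bar K_j^{1/2})$ and $v_n^2=\sum\bar b_j(1-\bar b_j)\asymp m$. Call a guess successful if at least $\sum\bar b_j-v_n$ of its signs are correct.

In both experiments the posterior is a product measure, so guessing each sign by its posterior mode is optimal. In $\cG(nf)$ these guesses are correct independently, with probabilities $\bar b_j$. The probability of success therefore tends to $\Phi(1)$.

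In $\cE_n$, given the regressors, the guesses are correct independently with probabilities $b_j$. Split $K_j-\bar K_j$ into a martingale and a predictable part. By (\ref{eq:lw}),
\[
\max_j\E|K_j-\bar K_j|\le Ca^2\{(n/m)^{1/2}+n^H/m\}\to0 .
\]
Hence $\sum b_j(1-b_j)/v_n^2\to1$ in probability. By the Berry--Esseen theorem, the optimal probability of success is
\begin{equation}\label{eq:succ}
\E\,\Phi\Big(1+v_n^{-1}\sum_j(b_j-\bar b_j)\Big)+o(1).
\end{equation}

The function $y\mapsto\Phi(y^{1/2})$ is concave. So $b_j-\bar b_j\le d_j(K_j-\bar K_j)$, where $d_j\asymp1$ is its derivative at $\bar K_j$. The function $F_n=\sum d_j\chi_j^2$ is uniformly bounded, and $|\int F_nf'|\asymp1$. Using (\ref{eq:lw}) again, we get
\[
\sum_jd_j(K_j-\bar K_j)=a^2\sum_i\Big\{F_n(X_i)-\int F_nf\Big\}
=a^2\Big\{-\int F_nf'\cdot\sum_iX_i^\circ+o_\P(n^H)\Big\},
\]
since the martingale part of the sum is $O_\P(n^{1/2})$. Consequently,
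\[
v_n^{-1}\sum_j(b_j-\bar b_j)\le\Gamma_nZ_n,\qquad Z_n\Rightarrow Z\sim N(0,1),
\]
where the constants $\Gamma_n\asymp n^{H-1}m^{1/2}$ are bounded away from zero. Along any subsequence with $\Gamma_n\to\Gamma\in(0,\infty]$, the upper limit of (\ref{eq:succ}) is at most
\[
\E\,\Phi(1+\Gamma Z)=\Phi\big((1+\Gamma^2)^{-1/2}\big)<\Phi(1),
\]
where the value for $\Gamma=\infty$ is $1/2$. Thus $\liminf_n\delta(\cE_n,\cG(nf);\Theta)>0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BR} Bickel, P. J. and Rosenblatt, M. (1973). On some global measures of the deviations of density function estimates. \emph{Ann. Statist.} \textbf{1} 1071--1095.

\bibitem{Bo} Bolthausen, E. (1982). Exact convergence rates in some martingale central limit theorems. \emph{Ann. Probab.} \textbf{10} 672--688.

\bibitem{BCLZ} Brown, L. D., Cai, T. T., Low, M. G. and Zhang, C.-H. (2002). Asymptotic equivalence theory for nonparametric regression with random design. \emph{Ann. Statist.} \textbf{30} 688--707.

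\bibitem{BL} Brown, L. D. and Low, M. G. (1996). Asymptotic equivalence of nonparametric regression and white noise. \emph{Ann. Statist.} \textbf{24} 2384--2398.

\bibitem{BZ} Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is $1/2$. \emph{Ann. Statist.} \textbf{26} 279--287.

\bibitem{DR1} Dalalyan, A. and Rei\ss, M. (2006). Asymptotic statistical equivalence for scalar ergodic diffusions. \emph{Probab. Theory Related Fields} \textbf{134} 248--282.

\bibitem{DR2} Dalalyan, A. and Rei\ss, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: The multidimensional case. \emph{Probab. Theory Related Fields} \textbf{137} 25--47.

\bibitem{Du} Dubins, L. E. (1968). On a theorem of Skorohod. \emph{Ann. Math. Statist.} \textbf{39} 2094--2097.

\bibitem{EMZ} Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: Quantitative bounds via martingale embedding. \emph{Ann. Probab.} \textbf{48} 2494--2524.

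\bibitem{GNe} Grama, I. G. and Neumann, M. H. (2006). Asymptotic equivalence of nonparametric autoregression and nonparametric regression. \emph{Ann. Statist.} \textbf{34} 1701--1732.

\bibitem{GNu} Grama, I. and Nussbaum, M. (2002). Asymptotic equivalence for nonparametric regression. \emph{Math. Methods Statist.} \textbf{11} 1--36.

\bibitem{HM} Hairer, M. and Mattingly, J. C. (2011). Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI} 109--117. Birkh\"auser, Basel.

\bibitem{IL} Ibragimov, I. A. and Linnik, Yu. V. (1971). \emph{Independent and Stationary Sequences of Random Variables}. Wolters-Noordhoff, Groningen.

\bibitem{LC} Le Cam, L. (1986). \emph{Asymptotic Methods in Statistical Decision Theory}. Springer, New York.

\bibitem{LLWW} Li, D., Liu, W., Wang, Q. and Wu, W. B. (2017). Simultaneous confidence bands in nonlinear regression models with nonstationarity. \emph{Statist. Sinica} \textbf{27} 1385--1400.

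\bibitem{LW} Liu, W. and Wu, W. B. (2010). Simultaneous nonparametric inference of time series. \emph{Ann. Statist.} \textbf{38} 2388--2421.

\bibitem{LZ} Luo, T. and Zhou, Z. (2026). Simultaneous inference for nonlinear time series, a sieve M-regression approach. arXiv:2605.02253.

\bibitem{NK} Neumann, M. H. and Kreiss, J.-P. (1998). Regression-type inference in nonparametric autoregression. \emph{Ann. Statist.} \textbf{26} 1570--1613.

\bibitem{Nu} Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.} \textbf{24} 2399--2430.

\bibitem{Re} Rei\ss, M. (2008). Asymptotic equivalence for nonparametric regression with multivariate and random design. \emph{Ann. Statist.} \textbf{36} 1957--1982.

\bibitem{Ro} Robinson, P. M. (1983). Nonparametric estimators for time series. \emph{J. Time Ser. Anal.} \textbf{4} 185--207.

\bibitem{SH} Schmidt-Hieber, J. (2014). Asymptotic equivalence for regression under fractional noise. \emph{Ann. Statist.} \textbf{42} 2557--2585.

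\bibitem{Tr} Tropp, J. A. (2011). Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.} \textbf{16} 262--270.

\bibitem{Ts} Tsirelson, V. S. (1975). The density of the distribution of the maximum of a Gaussian process. \emph{Theory Probab. Appl.} \textbf{20} 847--856.

\bibitem{ZW} Zhao, Z. and Wu, W. B. (2008). Confidence bands in nonparametric time series regression. \emph{Ann. Statist.} \textbf{36} 1854--1878.

\end{thebibliography}
\end{document}
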